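\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\fh}{\mathfrak{h}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Equidistribution at Arbitrary Valuations\\ of Finitely Generated Fields}
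\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

The equidistribution of points of small height was discovered by Szpiro--Ullmo--Zhang \cite{SUZ} at archimedean places of number fields. It was carried over to non-archimedean places by Chambert-Loir \cite{CL}, to semipositive metrics by Yuan \cite{Yua}, and to function fields by Faber \cite{Fab} and Gubler \cite{Gub1}. Yuan--Zhang \cite[Thm.~5.4.3]{YZ} extended it to quasi-projective varieties, at every place of a number field or a function field of one variable.

Yuan--Zhang also made two conjectures which extend their theorem to every valuation of a finitely generated field. One concerns small points, and the other concerns preperiodic points. Guo--Shang--Yang--Yuan \cite{GSYY} found a counterexample to the original form of the first conjecture, and its hypothesis was strengthened in the published version of \cite{YZ}. That counterexample affects neither the revised conjecture nor the conjecture on preperiodic points.

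The goal of this paper is to disprove both remaining conjectures, and to decide the conjecture on preperiodic points for abelian varieties. For abelian varieties, it is true at every valuation in characteristic zero, and false in every positive characteristic.

\subsection{The two conjectures}

Throughout, $k$ denotes $\ZZ$ or a field, and $F$ is a finitely generated extension of the fraction field of $k$. We fix a non-trivial absolute value $v$ of $F$, which is trivial on $k$ when $k$ is a field.

An integrable adelic line bundle $\ol L$ on a projective variety $X/F$ gives vector-valued heights $\fh_{\ol L}(x)$ and $\fh_{\ol L}(X)$ in $\wh{\mathrm{Pic}}(F/k)_\QQ$; see \cite[\S5.3]{YZ}. A sequence $\{x_m\}$ in $X(\ol F)$ is \emph{small} if $\fh_{\ol L}(x_m)$ converges to $\fh_{\ol L}(X)$ inside a finite-dimensional subspace of the adelic N\'eron--Severi space of $F/k$. This is the revised notion, as described in \cite[\S1.2]{GSYY}. The original notion asks only for numerical convergence.

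\begin{conj}[{\cite[Conj.~5.4.1]{YZ}}, revised form]\label{conj small}
Let $\ol L$ be a nef adelic line bundle on a projective variety $X/F$ with $\deg_L(X)>0$. The Galois orbits of any generic small sequence equidistribute in $X_v^\an$ for the equilibrium measure of $\ol L$.
\end{conj}

\begin{conj}[{\cite[Conj.~6.1.5]{YZ}}]\label{conj prep}
For a polarized dynamical system $(X,f,L)$ over $F$, the Galois orbits of any generic sequence of preperiodic points equidistribute in $X_v^\an$ for the canonical measure.
\end{conj}

For a polarized dynamical system, $X$ and all preperiodic points have vector-valued height zero, so the first conjecture implies the second.

Averaged versions of these statements go back to Moriwaki \cite{Mor}. Divisorial valuations are covered by Gubler \cite{Gub1}, Chen--Moriwaki \cite{CM}, and Biswas--Cai \cite{BC}. The closest result is that of \cite{GSYY}, which proves equidistribution at all \emph{fully transcendental} valuations. For $F$ transcendental over $\QQ$, this class contains no valuation induced by an embedding into $\CC$ or $\CC_p$.

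\subsection{Abelian varieties}

Our first two theorems put no restriction on $v$. A \emph{division point} of an abelian variety $A/F$ is a point of $A(\ol F)$ having a nonzero multiple in $A(F)$. It has a well-defined image in $A(F)\otimes\RR$.

\begin{thm}[arithmetic case]\label{thm arith}
Let $A$ be an abelian variety over a finitely generated extension $F$ of $\QQ$. Let $\{x_m\}$ be a generic sequence of torsion points, or more generally a generic sequence of division points tending to $0$ in $A(F)\otimes\RR$. Then the Galois orbits of $x_m$ equidistribute in $A_v^\an$ for the canonical measure, for every non-trivial valuation $v$ of $F$.
\end{thm}

These sequences are small in the revised sense, because the vector-valued N\'eron--Tate height is quadratic and $A(F)$ has finite rank. The substance of the theorem is the non-archimedean case, including torsion of order divisible by the residue characteristic.

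\begin{thm}[geometric case]\label{thm geom}
Assume that $k$ is a field, and let $A$ be an abelian variety over $F$. Let $\{x_m\}$ be a generic sequence of torsion points whose orders are invertible in $k$. Then the Galois orbits of $x_m$ equidistribute in $A_v^\an$ for the canonical measure, for every non-trivial valuation $v$ of $F$ trivial on $k$.
\end{thm}

Hence Conjecture \ref{conj prep} holds for $(A,[2])$ whenever $F$ has characteristic zero.

\subsection{Counterexamples}

The hypothesis on the orders in Theorem \ref{thm geom} cannot be removed.

\begin{thm}[preperiodic points]\label{thm p}
Conjecture \ref{conj prep} is false over every field $k$ of characteristic $p>0$. It fails in both of the following situations.
\begin{enumerate}
\item[(1)] There are a finitely generated extension $F/k$, a discrete valuation $v$ of $F$, and a geometrically simple abelian fourfold $A/F$ whose $p$-power torsion points are Zariski dense but avoid a neighborhood of the support of the canonical measure in $A_v^\an$.
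\item[(2)] Let $e\geq2$ be prime to $p$, set $q=p^e$, and write $(1-T)^{-1/e}=\sum_{i\geq0}\theta_iT^i$ in $1+T\FF_p[[T]]$. The substitution $s=-\sum_{i\geq0}\theta_it^{q^i}$ embeds $F=k(s,t)$ in $k((t))$. Let $v$ be the induced valuation. The endomorphism
$$f(y,z)=(y^q-y,\ z^q+sy+ty^p)$$
of $\PP^2_F$ has a generic sequence of preperiodic points whose Galois orbits do not equidistribute at $v$ for the canonical measure.
\end{enumerate}
\end{thm}

The transcendence degree in (2) is the least possible, by \cite[Thm.~5.4.3]{YZ}. Our last theorem disproves Conjecture \ref{conj small} over every base $k$, including $\ZZ$.

\begin{thm}[points of height zero]\label{thm zero}
Assume one of the following:
\begin{enumerate}
\item[(1)] $k=\ZZ$, the field $F$ is transcendental over $\QQ$, and $F_v$ is $\RR$, $\CC$, or a finite extension of $\QQ_p$;
\item[(2)] $k$ is a field, $F/k$ has transcendence degree at least two, and $F_v\simeq k((u))$.
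\end{enumerate}
Then there are a strongly nef adelic line bundle $\ol L$ on $X=\PP^1_F$ extending $\mathcal O(1)$, and a generic sequence $\{x_m\}$ with
$$\fh_{\ol L}(x_m)=\fh_{\ol L}(X)=0\quad\text{for all }m,$$
whose Galois orbits do not equidistribute at $v$ for the equilibrium measure.
\end{thm}

As these heights vanish exactly, no stronger notion of convergence of heights can repair Conjecture \ref{conj small}. We do not decide Conjecture \ref{conj prep} for general dynamical systems in characteristic zero, nor whether dimension four is the least possible in Theorem \ref{thm p}(1).

\subsection{Ideas of the proofs}

The proof of Theorem \ref{thm arith} uses Galois theory in place of the variational principle. The use of homotheties comes from the approach of Lang and Hindry \cite{Hin} to the Manin--Mumford conjecture. For equidistribution on complex tori by Galois theory, see Ratazzi--Ullmo \cite{RU} and Richard \cite{Ric}; our archimedean argument is of that type. The treatment of division points follows the Kummer theory of Ribet \cite{Rib}.

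At a non-archimedean valuation, we must also show that the orbits do not concentrate near a subvariety of the reduction. Homotheties produce long arithmetic progressions in each orbit. Szemer\'edi's theorem and noetherianity, combined as in Denis \cite{Den}, then replace the subvariety by a subgroup. The key local fact is that, in characteristic zero, torsion points detect endomorphisms of the reduction even on its formal group (Lemma \ref{detect}).

This fact fails in characteristic $p$, and Serre--Tate theory turns the failure into Theorem \ref{thm p}(1). Part (2) is an explicit additive analogue. Theorem \ref{thm zero} inserts polynomials which are very small at $v$, as used in \cite{GSYY}, into a non-autonomous iteration of the kind studied by Kawaguchi \cite{Kaw}.

\subsection{Notation and terminology}

We follow \cite{YZ} for adelic line bundles. A sequence is \emph{generic} if each proper closed subset contains only finitely many of its terms.

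Denote by $C$ the completion of an algebraic closure of $F_v$, and fix an embedding $\ol F\subset C$. If $v$ is non-archimedean, $O_C$ is its valuation ring. The value group of $C$ is then countable, by Abhyankar's inequality.

The group $G=\Gal(\ol F/F)$ carries its Haar probability measure. The uniform measure on the Galois orbit of $x$ is thus the law of the random point $\sigma x$, with $\sigma\in G$. All random points below take finitely many values.

For an abelian variety, equidistribution in $A_v^\an$ is equivalent to equidistribution in $A_C^\an$, since the measures are invariant under the local Galois group. To prove it, we may replace $F$ by a finite normal extension. Indeed, the old orbit measure is an average of the new orbit measures of finitely many conjugate sequences, each of which is generic.

\section{Local theory}

The goal of this section is to give a criterion for equidistribution in terms of arithmetic progressions. Let $A$ be an abelian variety over $C$, with canonical measure $\mu_A$.

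\subsection{Uniformization}

If $v$ is archimedean, set $\Sigma=A(\CC)$ and let $\trop$ be the identity map. Then $\mu_A$ is the Haar measure.

If $v$ is non-archimedean, Raynaud's uniformization \cite{BL} gives
$$A^\an=E^\an/M,\qquad 1\longrightarrow\mathbb G_m^r\longrightarrow E\overset{\pi}{\longrightarrow}B\longrightarrow0.$$
Here $M\simeq\ZZ^r$, and $B$ extends to an abelian scheme $\CB$ over $O_C$, with special fiber $\ol B$. There is a proper map $\trop:E^\an\to M_\RR$, additive on $E(C)$ and equal to the identity on $M$. It induces $\trop:A^\an\to\Sigma=M_\RR/M$. The ring $\End(A)$ acts on all these objects.

Let $\xi\in B^\an$ be the unique point reducing to the generic point of $\ol B$. The fiber $\pi^{-1}(\xi)$ is an analytic torus, and its monomial points form a section of $\trop$. This section descends to an embedding $\Sigma\to A^\an$, and $\mu_A$ is the image of the Haar measure of $\Sigma$; see \cite{Gub2,GS}.

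Fix a basis of $M$, and let $\Omega=[0,1)^r\subset M_\RR$. For $y\in A(C)$, denote by $\tilde y\in E(C)$ the lift with $\trop(\tilde y)\in\Omega$, and set $b(y)=\pi(\tilde y)$. Fix a projective embedding of $\CB$. A homogeneous form $Q$ over $O_C$ is \emph{primitive} if it does not vanish identically on $\ol B$. We write $\|Q\|=|Q|/\max_i|X_i|^{\deg Q}$.

\begin{lem}\label{criterion}
The laws of random points $y_m\in A(C)$ converge to $\mu_A$ if and only if the following hold:
\begin{enumerate}
\item[(a)] for every non-trivial character $\chi$ of $\Sigma$, the mean of $\chi(\trop y_m)$ tends to $0$;
\item[(b)] for every primitive $Q$, we have $\|Q(b(y_m))\|\to1$ in probability.
\end{enumerate}
Condition (b) is omitted if $v$ is archimedean.
\end{lem}

\begin{proof}
The archimedean case is Weyl's criterion. In the other case, the open sets $\{\|Q\|<\rho\}$, with $Q$ primitive and $\rho<1$, cover $B^\an\setminus\{\xi\}$. By compactness, (b) says that the law of $b(y_m)$ tends to $\delta_\xi$. The necessity of (a) and (b) now follows from the description of $\mu_A$.

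Assume (a) and (b). Let $\nu$ be a cluster point of the laws of $\tilde y_m$ on the compact space $\trop^{-1}(\ol\Omega)$. Then $\nu$ is supported on $\pi^{-1}(\xi)$, and its tropicalization is the Lebesgue measure. The completed residue field of $\xi$ has the same countable value group as $C$. Thus, above almost every point of $\Omega$, the valuations of the $r$ torus coordinates are rationally independent modulo this group. There, distinct terms of a Laurent polynomial have distinct absolute values, so the monomial point is the only point of $\pi^{-1}(\xi)$ with that tropicalization. Hence $\nu$ is carried by the monomial points, and its image in $A^\an$ is $\mu_A$.
\end{proof}

\subsection{Thin subgroups}

For the rest of this section, assume that $C$ has characteristic zero. Denote $\Lambda=\End(A)$.

\begin{defn}
A subgroup $U\subset A(C)_\tor$ is \emph{thin} if there is a nonzero $\beta\in\Lambda$ such that, for all $N\geq1$ and $\epsilon\in\Lambda$,
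$$\epsilon A[N]\subset U\quad\Longrightarrow\quad\beta\epsilon\in N\Lambda.$$
A sequence of random torsion points $g_m$ is \emph{diffuse} if $\Pr(Ng_m\in U)\to0$ for every thin $U$ and every $N\geq1$.
\end{defn}

\begin{lem}\label{module}
Let $P$ be a right $\Lambda$-module, free of finite rank over $\ZZ$, and let $\chi\in P$ be nonzero. If $\epsilon A[N]\subset U$ always implies $\chi\epsilon\in NP$, then $U$ is thin. In particular, for a non-trivial character $\chi$ of $\Sigma$, the kernel of $\chi\circ\trop$ on $A(C)_\tor$ is thin.
\end{lem}

\begin{proof}
As $\Lambda_\QQ$ is semisimple, there is a $\Lambda$-linear map $\lambda:P\to\Lambda$ with $\lambda(\chi)\ne0$. Take $\beta=\lambda(\chi)$. For the last assertion, let $P$ be the character group of $\Sigma$. The map $A[N]\to\Sigma[N]$ is surjective, and a character trivial on $\Sigma[N]$ is divisible by $N$.
\end{proof}

Now let $v$ be non-archimedean. Call a nonzero $\varpi\in O_C$ with $|\varpi|<1$ \emph{admissible} if
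$$\End(\CB\otimes O_C/\varpi)\longrightarrow\End(\ol B)$$
is bijective, and if $|\varpi|\geq|p|$ when the residue characteristic is $p>0$. The map is injective by rigidity. Its target is finitely generated, and the residue field is the direct limit of the rings $O_C/\varpi$. Therefore $\varpi$ is admissible once $|\varpi|$ is close enough to $1$.

\begin{lem}[detection by torsion points]\label{detect}
Let $\varpi$ be admissible. There is an integer $N_0\geq1$ with the following property. If $\psi\in\End(\ol B)$ kills the image of $B[N](C)$ in $\CB(O_C/\varpi)$, then $N_0\psi\in N\End(\ol B)$.
\end{lem}

\begin{proof}
If $N$ is invertible in $O_C$, then $\psi$ kills the \'etale group scheme $\ol B[N]$ and is divisible by $N$. It remains to treat powers of the residue characteristic $p>0$. Since $p^aB[p^n](C)=B[p^{n-a}](C)$ for $a\leq n$, it suffices to bound those $n\geq1$ for which some $\psi\notin p\End(\ol B)$ kills the image of $B[p^n](C)$.

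Such a $\psi$ is nonzero on the group scheme $\ol B[p]$. It kills the reduced part, because $B[p](C)$ surjects onto that part. Hence it is nonzero on the connected part. Choose coordinates $X=(X_1,\dots,X_d)$ on the formal group of $\CB$. Over the residue field, the ideal generated by $[p](X)$ contains $(X)^{n_0}$, with $n_0$ depending only on $B$. It follows that one coordinate of $\psi(X)$ has a lift $g\in O_C[[X]]$ whose reduction $\bar g$ has order less than $n_0$. By hypothesis,
$$|g(x)|\leq|\varpi|$$
whenever $x$ is congruent modulo $p$ to a $p^n$-torsion point of the formal group.

The substitution $Y=[p^n](X)$ makes $O_C[[X]]$ free of some finite rank $D$ over $O_C[[Y]]$. Let $g_n\in O_C[[Y]]$ be the norm of $g$. Suppose that $|y|\leq|p|^{n+2}$. Using the logarithm and the exponential, write $y=[p^n](x_0)$ with $|x_0|\leq|p|^2$. The $D$ preimages of $y$ are the translates of $x_0$ by torsion points, so $|g_n(y)|\leq|\varpi|^D$. Thus each coefficient $c$ of $g_n$ of total degree $j$ satisfies
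$$|c|\,|p|^{(n+2)j}\leq|\varpi|^D.$$

Over the residue field, $[p^n]$ is purely inseparable on the formal group, so $\bar g_n([p^n](X))=\bar g(X)^D$. Since $[p]$ factors through Frobenius, each coordinate of $[p^n](X)$ has order at least $p^n$ there. Therefore $g_n$ has a unit coefficient of degree at most $Dn_0/p^n$. We obtain
$$|p|^{(n+2)n_0/p^n}\leq|\varpi|<1,$$
which bounds $n$.
\end{proof}

For admissible $\varpi$ and $\chi\in\End(\ol B)$, denote by $U(\chi,\varpi)$ the group of torsion points of $A(C)$ having a lift $e\in E(C)$ with $\chi\pi(e)=0$ in $\CB(O_C/\varpi)$.

\begin{lem}\label{thin reduction}
If $\chi\neq0$, then $U(\chi,\varpi)$ is thin.
\end{lem}

\begin{proof}
The subgroup $\chi\pi(M)$ of $\CB(O_C/\varpi)$ is finitely generated. Let $N_1\geq1$ kill its torsion. Suppose that $\epsilon A[N]\subset U(\chi,\varpi)$. Any $b\in B[N](C)$ lifts to a point $e\in E[N](C)$, and some element of $\epsilon e+M$ is killed by $\chi\pi$. Thus $\chi\epsilon b$ is a torsion element of $\chi\pi(M)$, and $N_1\chi\epsilon b=0$. Lemma \ref{detect} gives $N_0N_1\chi\epsilon\in N\End(\ol B)$. Apply Lemma \ref{module} to the element $N_0N_1\chi$ of $P=\End(\ol B)$.
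\end{proof}

\subsection{Arithmetic progressions}

We state the main local result for a product $A=A'\times A''$, as this is needed for division points. Objects attached to the factors carry the same primes, and $\Omega=\Omega'\times\Omega''$. The case $A''=0$ is allowed.

\begin{prop}\label{progression}
Let $v$ be non-archimedean. Let $y_m=(y_m',y_m'')$ be random points of $A(C)$ such that $y_m''$ satisfies condition (b) of Lemma \ref{criterion}. Assume that for every $L\geq1$ there is a diffuse sequence $g_m$ in $A'$ such that $y_m+ig_m$ has the same law as $y_m$ for $0\leq i<L$. Then $y_m$ satisfies (b).
\end{prop}

\begin{proof}
Suppose not. After passing to a subsequence, there are a primitive $Q$, a number $\alpha>0$, and an element $\varpi$ admissible for $\CB'$, such that
$$\Pr\big(\|Q(b(y_m))\|\leq|\varpi|\big)\geq2\alpha.$$
Let $Y\subsetneq\ol B$ be the zero locus of $Q$. The set
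$Y''=\{b'':\ol B'\times\{b''\}\subset Y\}$
is a proper closed subset of $\ol B''$. Choose a primitive form $Q''$ vanishing on it.

\medskip\noindent\textit{Step 1: progressions in $Y$.}
The closed sets
$$Z_n=\{(b,c)\in\ol B\times\ol B':\ b+ic\in Y\text{ for }0\leq i\leq n\}$$
stabilize at some $n\geq1$. Let $(b,c)$ be a geometric generic point of a component of $Z_n$. The Zariski closure $H$ of $\{ic:i\geq0\}$ is a subgroup, and $b+H\subset Y$. If $H$ is all of $\ol B'$, then $b''\in Y''$. Otherwise a nonzero endomorphism of $\ol B'$ kills $H$. This endomorphism is defined over the residue field of $C$, since that field is algebraically closed. Hence there are nonzero $\chi_1,\dots,\chi_a\in\End(\ol B')$ with
$$Z_n\subset\{Q''(b'')=0\}\cup\bigcup_l\{\chi_l(c)=0\}.$$

The same equations define closed subschemes of finite presentation over $O_C/\varpi$, with the same underlying sets. So a power of the product of the ideals on the right lies in the ideal on the left. As $O_C$ is a valuation ring, there is an admissible $\varpi'$ with the following property. If $b\in B(C)$ and $c\in B'(C)$ satisfy $\|Q(b+ic)\|\leq|\varpi|$ for $0\leq i\leq n$, then
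\begin{equation}\label{alternative}
\|Q''(b'')\|\leq|\varpi'|,\qquad\text{or}\qquad\chi_l(c)=0\text{ in }\CB'(O_C/\varpi')\text{ for some }l.
\end{equation}

\medskip\noindent\textit{Step 2: progressions of lifts.}
By Szemer\'edi's theorem \cite{Sze}, choose $L$ so that every subset of $\{0,\dots,L-1\}$ of density at least $2^{-r}\alpha$ contains a non-constant progression of $n+1$ terms. Take the corresponding $g_m$. With probability at least $\alpha$, at least $\alpha L$ indices $i<L$ satisfy $\|Q(b(y_m+ig_m))\|\leq|\varpi|$.

Divide $\Omega$ into $2^r$ half-open cubes of side $1/2$. On the above event, we find such indices $i_0,i_0+j,\dots,i_0+nj$, with $1\leq j<L$, for which the distinguished lifts $e_0,\dots,e_n\in E(C)$ have tropicalizations in a single cube. Each $e_{i-1}-2e_i+e_{i+1}$ lies in $M$ and has coordinates in $(-1,1)$, so it is zero. Thus $e_i=e_0+ie$, where $e\in E'(C)$ lifts $jg_m$.

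Apply \eqref{alternative} to $\pi(e_0)$ and $\pi(e)$. With probability at least $\alpha$, either $\|Q''(b(y_m''))\|\leq|\varpi'|$, or $L!\,g_m\in U(\chi_l,\varpi')$ for some $l$. Each of these finitely many events has probability tending to zero, by the hypotheses and Lemma \ref{thin reduction}. This is a contradiction.
\end{proof}

\section{Equidistribution on abelian varieties}

In this section, we prove Theorems \ref{thm arith} and \ref{thm geom}. Until \S\ref{sec geom}, the field $F$ is finitely generated over $\QQ$. We enlarge it so that all endomorphisms of $A_{\ol F}$ are defined over $F$.

\subsection{Galois representations}

Choose an embedding $\ol F\subset\CC$, unrelated to $v$, and set
$$H=H_1(A(\CC),\ZZ),\qquad R=\End_\Lambda(H).$$
Then $A_\tor=H_\QQ/H$, and $G$ acts on it through $(R\otimes\wh\ZZ)^\times$. We use three known results.
\begin{enumerate}
\item[(G1)] For some $c\geq1$, the image of $G$ contains the group $(\wh\ZZ^\times)^c$ of $c$-th powers. This is Serre's theorem; see \cite[Thm.~3]{Win}.
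\item[(G2)] For every prime $\ell$, every open subgroup of $G$ spans $R\otimes\QQ_\ell$. This is Faltings' theorem \cite{Fal}.
\item[(G3)] Given $n$, for all sufficiently large primes $\ell$, every open subgroup of index at most $n$ spans $R/\ell R$.
\end{enumerate}
For (G3), Masser--W\"ustholz \cite{MW} prove over a number field that $A[\ell]$ is semisimple with commutant $\Lambda/\ell\Lambda$, once $\ell$ exceeds a bound depending only on the dimension, the Faltings height, and the degree of the field. The double centralizer theorem gives the stated form.

These references treat number fields. In general, $A$ has a specialization over a number field with the same geometric endomorphism ring \cite[Cor.~1.5]{Noo}. The Galois image of the specialization is a subgroup of that of $A$, so all three statements hold over $F$.

\begin{lem}\label{subspace}
Given $\alpha\in(0,1]$ and $n\geq1$, there is $n'$ with the following property. Let $V$ be an algebra of dimension at most $n$ over $\FF_\ell$ or $\QQ_\ell$, and let $G\to V^\times$ be a continuous homomorphism. If the preimage of a proper subspace has measure at least $\alpha$, then some open subgroup of index at most $n'$ does not span $V$.
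\end{lem}

\begin{proof}
The measure of a subspace will mean that of its preimage. Set $\alpha_n=\alpha$ and $\alpha_{i-1}=\alpha_i^2/9$. Choose a proper subspace $W$ of least dimension $i$ among those of measure at least $\alpha_{\dim W}$. The translates $\sigma W$ have equal measures, and two distinct translates meet in measure less than $\alpha_{i-1}$. A union of $\lceil2/\alpha_i\rceil$ distinct translates would have measure at least
$$2-\tfrac12(3/\alpha_i)^2\alpha_{i-1}>1.$$
So the stabilizer $G'$ of $W$ has index at most $3/\alpha_0$. The space $W$ contains a unit $w$, and the span of $G'$ lies in $Ww^{-1}$.
\end{proof}

\begin{prop}\label{galois thin}
Let $U\subset A_\tor$ be thin, and let $\alpha>0$. There is a nonzero endomorphism of $A$ which kills every torsion point $x$ with $\Pr(\sigma x\in U)\geq\alpha$.
\end{prop}

\begin{proof}
We first bound the order of a continuous homomorphism $\lambda:R\otimes\wh\ZZ\to\QQ/\ZZ$ which vanishes on a subset of $G$ of measure at least $\alpha$. If a prime $\ell$ divides the order, then a multiple of $\lambda$ is a nonzero linear form on $R/\ell R$. Lemma \ref{subspace} and (G3) bound $\ell$. Suppose that arbitrarily high powers of a fixed $\ell$ occur. Then there are surjective linear forms $\lambda_j:R\otimes\ZZ_\ell\to\ZZ_\ell$ with $\Pr(\lambda_j(\sigma)\in\ell^j\ZZ_\ell)\geq\alpha$. A limit of these forms is nonzero and vanishes with probability at least $\alpha$. This contradicts Lemma \ref{subspace} and (G2).

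Thus one integer $N_\alpha\geq1$ kills all such $\lambda$. Apply this to $\lambda(r)=\psi(rx)$, for every character $\psi:A_\tor/U\to\QQ/\ZZ$. We obtain $Rx'\subset U$, where $x'=N_\alpha x$.

The faithful module $H_\QQ$ over the semisimple algebra $R_\QQ$ is a generator. So there are $R$-linear maps $\phi_i:H\to R$ and elements $h_i\in H$ such that $\sum_i\phi_i(h_i)$ is a positive integer $N_2$. Write $x'=w/N$ with $w\in H$. The map $\epsilon_i:h\mapsto\phi_i(h)w$ commutes with $R$, so it belongs to $\Lambda_\QQ\cap\End(H)=\Lambda$. We have
$$\epsilon_iA[N]\subset Rx'\subset U,\qquad N_2x'=\sum_i\epsilon_i(h_i/N).$$
If $\beta$ is as in the definition of thinness, then $\beta\epsilon_i\in N\Lambda$ for all $i$. Hence $N_2N_\alpha\beta x=0$.
\end{proof}

\begin{lem}\label{homothety}
For every $L\geq1$ there is $\delta\in\wh\ZZ$, dividing a positive integer, such that $1+i\delta\in(\wh\ZZ^\times)^c$ for $0\leq i<L$.
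\end{lem}

\begin{proof}
Color $1,\dots,\ell-1$ by their classes modulo $c$-th powers in $\FF_\ell^\times$. For large $\ell$, van der Waerden's theorem gives a non-constant monochromatic progression $a+id$ of at least $L$ terms. By Hensel's lemma, the unit $\delta_\ell=d/a$ works in $\ZZ_\ell$. For the remaining primes, let $\delta_\ell$ be a sufficiently high power of $\ell$.
\end{proof}

\subsection{Torsion points}

\begin{proof}[Proof of Theorem \ref{thm arith}: torsion case]
Set $y_m=\sigma x_m$. By genericity, a fixed nonzero endomorphism kills only finitely many $x_m$. Proposition \ref{galois thin} shows that $y_m$ is diffuse.

Let $\chi$ be a non-trivial character of $\Sigma$. By Lemma \ref{module}, the order of the root of unity $\chi(\trop y_m)$ tends to infinity in probability. Its law is invariant under $(\wh\ZZ^\times)^c$ by (G1). If $\zeta$ has order $N$, and $S$ is the group of $c$-th powers in $(\ZZ/N)^\times$, then
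$$|S|\,\Big|\sum_{a\in S}\zeta^a\Big|^2\leq\sum_{j\bmod N}\Big|\sum_{a\in S}\zeta^{aj}\Big|^2=N|S|.$$
As $|S|=N^{1-o(1)}$, the mean of $\zeta^a$ over $S$ tends to zero when $N\to\infty$. This proves condition (a) of Lemma \ref{criterion}.

For (b), take $\delta$ from Lemma \ref{homothety} and set $g_m=\delta y_m$. This sequence is diffuse, because $\delta$ divides a positive integer and subgroups of $A_\tor$ are $\wh\ZZ$-modules. The point $y_m+ig_m=(1+i\delta)y_m$ has the law of $y_m$. Apply Proposition \ref{progression} with $A''=0$.
\end{proof}

\subsection{Division points}

\begin{proof}[Proof of Theorem \ref{thm arith}: general case]
It suffices to show that every subsequence has an equidistributed subsequence. By a diagonal argument, assume that for each $\epsilon\in\Lambda$, the points $\epsilon x_m$ are either eventually torsion or eventually non-torsion. The endomorphisms of the first kind form a saturated left ideal, generated over $\QQ$ by an idempotent $e$. Let $A'$ and $A''$ be the abelian subvarieties attached to $1-e$ and $e$.

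Lift $x_m$ through the isogeny $A'\times A''\to A$. An isogeny pushes orbit measures to orbit measures, and the canonical measure to the canonical measure. So we may assume that
$$A=A'\times A'',\qquad x_m=(x_m',x_m''),$$
that $x_m''$ is torsion, and that $\beta x_m'$ is eventually non-torsion for every nonzero $\beta\in\End(A')$. The torsion case applies to $x_m''$.

Let $G_1\subset G$ be the kernel of the action on $A_\tor$. Then
$$W_m=\{\sigma x_m'-x_m':\sigma\in G_1\}$$
is a finite $G$-stable subgroup of $A'_\tor$. The orbit measure of $x_m$ is invariant under translation by $W_m$.

We claim that a nonzero $\beta\in\End(A')$ kills only finitely many $W_m$. Take $\delta$ from Lemma \ref{homothety} with $L=2$, write $\delta'\delta=N_3\in\ZZ_{>0}$, and let $\tau\in G$ act on torsion by $1+\delta$. Suppose that $\beta W_m=0$. Then $y=\beta x_m'$ is fixed by $G_1$, and $z=\tau y-y$ is torsion. As $\tau$ is central modulo $G_1$,
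$$\delta(\sigma y-y)=\sigma z-z,\qquad\sigma\in G.$$
Hence $N_3y-\delta'z\in A'(F)$. The group $A'(F)$ is finitely generated, so its image in $A'(F)\otimes\RR$ is discrete. For large $m$, this forces $y$ to be torsion, which proves the claim.

Let $g_m$ be uniform on $W_m$ and independent of $\sigma$. This sequence is diffuse. Otherwise, for some thin $U$ and some $N$, the subgroups $\{w\in W_m:Nw\in U\}$ would have bounded index along a subsequence. Then $N'W_m\subset U$ for a fixed $N'$, and Proposition \ref{galois thin} would contradict the claim.

Condition (b) for $\sigma x_m$ now follows from Proposition \ref{progression}. For (a), a character which is non-trivial on $\Sigma'$ is non-trivial on $W_m$ for large $m$, by Lemma \ref{module}. Its mean is then zero. The other characters factor through $\Sigma''$ and are covered by the torsion case.
\end{proof}

\subsection{Geometric case}\label{sec geom}

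Here homotheties are not available. We instead compare $v$ with a divisorial valuation having the same center.

\begin{proof}[Proof of Theorem \ref{thm geom}]
By Gabber's lemma \cite{Del}, after a finite extension of $F$, there is a normal projective model $S$ of $F/k$ over which $A$ extends to a semi-abelian scheme. Let $s\in S$ be the center of $v$. It is not the generic point. Blowing up its closure and normalizing, we obtain a divisorial valuation $w$ with center $s$. The theorem holds at $w$ by \cite[Thm.~1.1]{Gub1}; see also \cite{GSYY}.

Let $\CR$ be the completion of the strict henselization of $\mathcal O_{S,s}$. It is a normal local domain, with maximal ideal $\mathfrak m$ and residue field $\kappa$. Each of $v$ and $w$ gives a continuous local homomorphism from $\CR$ to the corresponding ring $O_C$. In both cases $\Spec C$ maps into the connected open subset $V\subset\Spec\CR$ over which the semi-abelian scheme is abelian.

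We use the degeneration data of Faltings--Chai \cite[Chap.~II--III]{FC}. They consist of an extension $\pi:\mathcal E\to\CB$ of an abelian scheme over $\CR$ by a split torus, and a lattice $M\to\mathcal E(V)$ whose projection to $\CB$ is defined over $\CR$. Over $V$, they give
$$A[N]=\{(e,a)\in\mathcal E\times M:Ne=a\}\big/\{(a,Na):a\in M\};$$
see \cite[Cor.~III.7.3]{FC}. Their base change to either ring $O_C$ is Raynaud's uniformization. Use the same $\Omega\subset M_\RR$ at $v$ and at $w$.

Let $N$ be the order of $x_m$. As $N$ is invertible, the scheme
$$P_N=\{(b,a)\in\CB\times M:\ Nb=\pi(a),\ a/N\in\Omega\}$$
is finite \'etale over $\CR$, and hence constant. The closed point of $x_m$ determines an open and closed subscheme of $A[N]_V$, which maps to $(P_N)_V$. Since $V$ is connected, the number of its points above a given element of $P_N(\CR)$ is the same in all geometric fibers. Thus a single probability measure $\nu_m$ on $\Omega\times\CB(\CR)$ induces the law of $(\trop\sigma x_m,\,b(\sigma x_m))$ at both valuations.

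Condition (a) of Lemma \ref{criterion} therefore passes from $w$ to $v$. For (b), note that $|\cdot|_w$ is bounded on $\mathfrak m$ by a constant less than $1$. Applying (b) at $w$ to forms over $\CR$, we see that the $\nu_m$-probability of reducing into a given proper closed subset of $\CB_\kappa$ tends to zero. The same holds for a proper closed subset over any extension of $\kappa$, since its $\kappa$-points lie in a proper closed subset over $\kappa$. So at $v$, each primitive $Q$ satisfies $\|Q(b(\sigma x_m))\|=1$ with probability tending to one. This proves (b).
\end{proof}

\section{Counterexamples in positive characteristic}

The goal of this section is to prove Theorem \ref{thm p}. In both parts, we construct a Zariski dense, Galois stable set of preperiodic points which are unramified at $v$ and reduce into a proper subvariety.

\subsection{An abelian fourfold}

\begin{proof}[Proof of Theorem \ref{thm p}(1)]
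Denote $O=\ol\FF_p[[u]]$.

\medskip\noindent\textit{Step 1: a $p$-divisible group.}
In the moduli space of principally polarized abelian threefolds over $\ol\FF_p$, the locus of $p$-rank zero has pure dimension three \cite{Kob}, while the supersingular locus has dimension two \cite{LiO}. Hence there is a principally polarized abelian threefold $\mathcal J$ over $O$ whose special fiber is supersingular and whose generic fiber has slopes $1/3$ and $2/3$. Set
$$\CG=(\QQ_p/\ZZ_p)\times\mu_{p^\infty}\times\mathcal J[p^\infty].$$
It has a principal quasi-polarization $\lambda$, which pairs the first two factors. Its special fiber $\CG_0$ has slopes $0$ and $1$ with multiplicity one, and slope $1/2$ with multiplicity six.

\medskip\noindent\textit{Step 2: an abelian scheme.}
By Lenstra--Oort \cite{LeO}, there is a simple abelian surface $A_1$ over $\ol\FF_p$ with slopes $0,1/2,1/2,1$. Let $A_2$ be a supersingular abelian surface, and choose a polarization on $A_1\times A_2$. This fourfold has the Newton polygon of $\CG_0$.

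Over an algebraically closed field, quasi-polarized $p$-divisible groups with the same Newton polygon are quasi-isogenous, compatibly with their quasi-polarizations; see \cite[\S3]{Oor}. So there is a polarized abelian variety $A_0$, isogenous to $A_1\times A_2$, whose quasi-polarized $p$-divisible group is $(\CG_0,p^{2n}\lambda)$ for some $n$. By the Serre--Tate theorem \cite[Thm.~1.2.1]{Kat} and Grothendieck's existence theorem, $A_0$ lifts to a projective abelian scheme $\CA$ over $O$ with $\CA[p^\infty]=\CG$. Let $A$ be its generic fiber.

\medskip\noindent\textit{Step 3: the torsion points.}
We claim that $A$ is geometrically simple. By the symmetry of Newton polygons, a non-trivial isogeny decomposition would consist of an ordinary elliptic curve and a threefold with slopes $1/3,2/3$. Both factors would have good reduction over a finite extension. The threefold would reduce to one of $p$-rank zero, so $A_0$ would have an ordinary elliptic factor. This is impossible, as $A_0$ is isogenous to $A_1\times A_2$.

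Let $\Gamma$ be the group of geometric $p$-power torsion points of $A$. It consists exactly of the sections of the factor $\QQ_p/\ZZ_p$ of $\CG$. Thus $\Gamma\subset\CA(O)$. Since $\Gamma$ is infinite and $A$ is simple, $\Gamma$ is Zariski dense in $A$.

On the other hand, $A_0$ contains an abelian surface $Y$ isogenous to $A_1$. The $p$-power torsion of $Y(\ol\FF_p)$ is an infinite subgroup of that of $A_0(\ol\FF_p)$, which is $\QQ_p/\ZZ_p$. These groups are equal, so all points of $\Gamma$ reduce into $Y$.

\medskip\noindent\textit{Step 4: descent.}
Embed $\CA$ in a projective space over $O$. Choose a form $Q$ over $\ol\FF_p$ which vanishes on $Y$ but not on $A_0$. Then $\|Q\|\leq|u|<1$ on $\Gamma$. As $A$ has good reduction, its canonical measure is the Dirac measure at the point $\xi$, where $\|Q\|=1$.

Let $F_0\subset\ol\FF_p((u))$ be a finitely generated field containing $u$, over which $A$, its embedding, and $Q$ are defined. Let $F$ be the compositum of $k$ and $F_0$ in $\ol k((u))$, with the $u$-adic valuation $v$. The continuous function $\|Q\|$ is defined on $A_v^\an$, and it separates $\Gamma$ from the support of the canonical measure.

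Finally, $\Gamma$ is Galois stable. As $\ol F_0$ is countable, a diagonal argument gives a sequence in $\Gamma$ which is generic over $\ol F_0$, and hence over $F$. This sequence contradicts Conjecture \ref{conj prep} for $(A,[2])$.
\end{proof}

\subsection{An endomorphism of the plane}

\begin{proof}[Proof of Theorem \ref{thm p}(2)]
Write $\theta(T)=(1-T)^{-1/e}$. If $\sum_i\theta_it^{q^i}$ were algebraic over $\FF_p(t)$, its coefficient sequence would be automatic by Christol's theorem \cite{Chr}. Then $(\theta_i)$ would be eventually periodic, and $\theta$ would be rational. This is impossible, as $\theta^e$ has a simple pole. So the series is transcendental over $\FF_p(t)$. It is also transcendental over $k(t)$, as one sees by expanding a relation in an $\FF_p$-basis of $k$. This gives the embedding $F\subset k((t))$.

The leading forms of $f$ are $y^q$ and $z^q$, and its coefficients are integral at $v$. Thus $f$ is an endomorphism of $\PP^2$ of algebraic degree $q$ with good reduction. Its canonical measure is the Dirac measure at the Gauss point, where $|y|=|z|=1$.

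Let $\CN=\bigcup_n\FF_{p^{p^n}}$, and let $\tau(y)=y^p$. The operator $\tau$ is locally unipotent on $\CN$, so $D=1-\tau^{-e}$ is locally nilpotent. The commuting locally unipotent operators $\tau$ and $\theta(D)$ have the same $e$-th power. As $p\nmid e$, they are equal. Define
$$c_j=\sum_{i\geq0}\theta_{j+1+i}\,t^{q^i}\in t\FF_p[[t]],\qquad
\phi(y)=\sum_{j\geq0}c_j\,D^j\tau^{-e}(y),\quad y\in\CN.$$
The second sum is finite, and $|\phi(y)|\leq|t|$. We have $c_{j-1}-c_j^q=\theta_jt$ for $j\geq1$, and $c_0^q=-s-t$. Since $y^q-y=\tau^eD(y)$, it follows that
$$\phi(y^q-y)-\phi(y)^q=\sum_{j\geq1}(c_{j-1}-c_j^q)D^jy-c_0^q\,y=sy+t\,\theta(D)y=sy+ty^p.$$
Therefore the graph $\Gamma=\{(y,\phi(y)):y\in\CN\}$ is stable under $f$. The map $h(y)=y^q-y$ is locally nilpotent on $\CN$, so each point of $\Gamma$ is sent by an iterate of $f$ to the fixed point $(0,0)$. In particular, these points are preperiodic and algebraic over $F$.

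The second coordinate of the equation $f^n(y,z)=(0,0)$ reads
\begin{equation}\label{inseparable}
z^{q^n}+\sum_{i=0}^{n-1}\big(s\,h^i(y)+t\,h^i(y)^p\big)^{q^{n-1-i}}=0.
\end{equation}
It determines $z$ from $y$. As $\CN$ is Galois stable, so is $\Gamma$.

Choose distinct nonzero $y_m\in\CN$, and set $x_m=(y_m,\phi(y_m))$. The least $n_m$ with $h^{n_m}(y_m)=0$ tends to infinity. For $y=y_m$ and $n=n_m$, the sum in \eqref{inseparable}, viewed in $\ol k(s,t)$, has $s$-derivative $h^{n_m-1}(y_m)\ne0$. So it is not a $p$-th power, and $\phi(y_m)$ has degree $q^{n_m}$ over $\ol k(s,t)$. For a nonzero $P\in F[y,z]$, the polynomial $P(y_m,z)$ is nonzero for large $m$ and has bounded degree. Hence $P(x_m)\ne0$ for large $m$, and $\{x_m\}$ is generic.

All conjugates of $x_m$ lie in the compact set $\{|y|\leq1,\ |z|\leq|t|\}$, which does not contain the Gauss point. The proof is finished.
\end{proof}

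\section{Points of height zero}

In this section, we prove Theorem \ref{thm zero}. The adelic line bundle is obtained by composing quadratic polynomials which fix $0$ and are extremely close to $z^2$ at $v$.

\subsection{Small polynomials}

In case (1), choose $t\in F$ transcendental over $\QQ$ with $|t|_v\leq1$, and set $\mathcal V=\Spec\ZZ[t]$. In case (2), choose $s,t\in F$ algebraically independent over $k$ with $|s|_v,|t|_v\leq1$, and set $\mathcal V=\Spec k[s,t]$. Let $g_\partial$ be the Green function on $\mathcal V^\an$ of a boundary divisor supported at infinity.

There are constants $c,c'>0$ and, for all large $n$, nonzero $P_n\in\mathcal O(\mathcal V)$ such that
$$\log|P_n|_v\leq-cn^2,\qquad\log^+|P_n|\leq c'n\,g_\partial\quad\text{on }\mathcal V^\an.$$
In case (1), apply the pigeonhole principle to the $2^{n^2}$ polynomials of degree less than $n$ with coefficients in $[0,2^n)$. Their values lie in a ball of radius $n2^n$ in the local field $F_v$. In case (2), the polynomials of degree at most $n$ form a space of dimension greater than $n^2/2+1$, so one of them vanishes to order at least $n^2/2$ in $k[[u]]$.

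Choose integers $j_i$, strictly increasing, with $2^{j_i}\geq4^i$. For large $i$, set
$$a_{j_i}=P_{2^i}^{\,e_i},\qquad e_i=\lceil2^{j_i}/(4^ic)\rceil,$$
and set $a_j=0$ for all other $j\geq1$. Then infinitely many $a_j$ are nonzero, and
\begin{equation}\label{small a}
|a_j|_v\leq2^{-2^j},\qquad2^{-j}\log^+|a_j|\leq\epsilon_jg_\partial\quad\text{with}\quad\sum_j\epsilon_j<\infty.
\end{equation}
Indeed, we can take $\epsilon_{j_i}=O(2^{-i})$.

\subsection{The adelic line bundle}

Define $\Phi_0=z$ and $\Phi_j=\Phi_{j-1}(\Phi_{j-1}+a_j)$. Then $\Phi_j$ is monic of degree $2^j$, so it defines a morphism $\PP^1_{\mathcal V}\to\PP^1_k$. Endow $\mathcal O(1)$ on the target with its standard nef structure, given by the maximum norm, and set
$$\ol L_j=2^{-j}\Phi_j^*\ol{\mathcal O(1)}.$$
This is a nef model adelic line bundle on $\PP^1_{\mathcal V}$. It is represented by the divisor $[\infty]$ with Green function $g_j=2^{-j}\log^+|\Phi_j|$.

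For every absolute value,
$$\big|\log^+|w^2+aw|-2\log^+|w|\big|\leq2\log^+|a|+2\log^+|2|.$$
By \eqref{small a}, the sequence $g_j$ is Cauchy in the boundary topology. By \cite[\S\S3.3--3.4]{YZ}, the $\ol L_j$ converge to a strongly nef adelic line bundle $\ol L$, with Green function $g=\lim g_j$. We pull it back to $X=\PP^1_F$.

\begin{proof}[Proof of Theorem \ref{thm zero}]
For each $j$ with $a_j\neq0$, choose a root of $\Phi_{j-1}+a_j$. It is a root of $\Phi_j$ but not of $\Phi_{j-1}$. These roots are therefore distinct, and they form a generic sequence $\{x_m\}$.

If $\Phi_j(x)=0$, then $\Phi_i(x)=0$ for all $i\geq j$. So $g$ vanishes at every valuation of $F(x)$, and $\ol L|_x$ is trivial. This gives $\fh_{\ol L}(x_m)=0$.

Let $s_\infty$ and $s_0=zs_\infty$ be the standard sections of $\mathcal O(1)$. At any non-trivial valuation of the function field of $\mathcal V$, the measure $c_1(\ol L_j)$ is supported on $\{|\Phi_j|=1\}$. The formula for the Deligne metric \cite[\S\S4.2, 4.6]{YZ} gives
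$$-\log\|\langle s_\infty,s_0\rangle\|_j=\int g_j\,c_1(\ol L_j)+(g_j-\log|z|)(\infty)=0,$$
where the last term vanishes because $\Phi_j$ is monic. These valuations are dense in $\mathcal V^\an$ by \cite[Lem.~3.1.1]{YZ}. Thus the same section trivializes every $\langle\ol L_j,\ol L_j\rangle$, and it trivializes the limit $\langle\ol L,\ol L\rangle$. Hence $\fh_{\ol L}(X)=0$.

It remains to compare the measures at $v$. Suppose that $|z|\geq1/2$. We claim that $|\Phi_j(z)|\geq2\cdot4^{-2^j}$ for all $j$. This holds for $j=0$. If it holds for $j-1$, then $|a_j|_v\leq|\Phi_{j-1}(z)|/2$ by \eqref{small a}, so $|\Phi_j(z)|\geq|\Phi_{j-1}(z)|^2/2$. The claim follows, and all conjugates of all $x_m$ lie in $\{|z|<1/2\}$.

If $|z|\leq3/4$, then $|\Phi_j(z)|\leq3/4$ for all $j$, since $|a_j|_v\leq1/4$. So the measures $c_1(\ol L_j)_v$, and their limit $c_1(\ol L)_v$, are supported in $\{|z|\geq3/4\}$. The Galois orbits of $x_m$ cannot converge to this measure.
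\end{proof}

\end{document}
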